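\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F_2}
\newcommand{\Emb}{\mathrm{Embed}}
\newcommand{\HT}{\mathrm{H10}}

\title{Inversions in complexes and undecidability of embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem $\Emb(k,M)$ of deciding whether a $k$-dimensional complex embeds in a fixed manifold $M$ of dimension $2k$. Pat\'ak and Tancer asked when it is decidable. Like a sequence of inversions in a tournament, an embedding is recorded by vectors in a space with a bilinear form. We show that such representations encode arbitrary systems of polynomial equations. If $k\geq3$ and $M$ is closed and $(k-1)$-connected with $H_k(M)\neq0$, for instance if $M=S^k\times S^k$, then $\Emb(k,M)$ is polynomially equivalent to Hilbert's tenth problem over $\Q$. For every $k\geq2$ we construct a closed $2k$-manifold for which the problem is undecidable. For large $k$ it can be taken simply connected.

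\medskip\noindent{\bf R\'esum\'e. Inversions dans les complexes et ind\'ecidabilit\'e du plongement.}
Pour $k\geq3$, d\'ecider si un $k$-complexe se plonge dans une $2k$-vari\'et\'e fix\'ee $M$, ferm\'ee, $(k-1)$-connexe et telle que $H_k(M)\neq0$, \'equivaut au dixi\`eme probl\`eme de Hilbert sur $\Q$. Pour tout $k\geq2$, il existe une $2k$-vari\'et\'e ferm\'ee, simplement connexe si $k$ est grand, pour laquelle le probl\`eme du plongement est ind\'ecidable.
\end{abstract}

\section*{Abridged version}

Let $M$ be a fixed closed piecewise linear (PL) manifold of dimension $2k$. The problem $\Emb(k,M)$ takes as input a finite simplicial complex of dimension at most $k$ and asks whether it has a PL embedding in $M$. It is solvable in linear time if $M$ is a surface \cite{Mo}, and in polynomial time if $M=S^{2k}$ and $k\geq3$ (see \cite{MTW}). Pat\'ak and Tancer ask for which $M$ it is decidable \cite[Question 9]{PT}. For $(k-1)$-connected $M$ and $k\geq3$ they reduce it to special systems of quadratic equations over $\Z$, which they suspect to be algorithmically solvable for sufficiently nice $M$. To our knowledge no undecidable case was known; the undecidability results of \cite{MTW} concern codimension at most one.

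Our setting resembles that of Belkhechine, Bouaziz, Boudabbous and Pouzet \cite{BBBP}. A sequence of $m$ inversions assigns a vector of $\F^m$ to each vertex, and the scalar product tells which pairs have changed. Counting inversions thus becomes the problem of representing a graph by a bilinear form. Here the vertices are the $k$-faces of a complex, the graph records their crossings, and the form is the intersection form of $M$. The link between such representations and embeddings is known, see \cite{FK} for graphs and \cite{PT} for complexes. What we add is an operation, the gluing of two faces, with which any homogeneous linear equations can be imposed on a matrix of products of the representing vectors. Let $\HT(\Q)$ be the problem of deciding whether a system of polynomial equations with integer coefficients has a rational solution.

\begin{main}\label{A}
Let $k\geq3$ and let $M$ be a closed $(k-1)$-connected PL $2k$-manifold with $H_k(M;\Z)\neq0$. Then $\Emb(k,M)$ and $\HT(\Q)$ reduce to each other in polynomial time.
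\end{main}

When $H_k(M;\Z)=0$ the problem is polynomial, as for the sphere. Theorem~\ref{A} is an equivalence and does not decide $\HT(\Q)$. It says that an algorithm for any one of these manifolds exists if and only if there is an algorithm for rational points. Rational numbers appear because the representing vectors can be multiplied by any odd integer. In less connected manifolds this scaling can be prevented, and we obtain unconditional results.

\begin{main}\label{B}
For every $k\geq2$ there is a closed smooth $2k$-manifold $M$ such that $\Emb(k,M)$ is undecidable. In particular, no algorithm recognizes the $2$-complexes that embed in a certain closed $4$-manifold.
\end{main}

\begin{main}\label{C}
For every $k\geq417$ there is a closed smooth simply connected $2k$-manifold $M$ such that $\Emb(k,M)$ is undecidable.
\end{main}

Thus surfaces form the only dimension in which the problem is always decidable. The three theorems also hold for topological embeddings. We do not classify all manifolds, and we say nothing about $\Emb(2,S^4)$.

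\section{Terminology}

Throughout, $k\geq2$ and $\varepsilon:=(-1)^k$. A \emph{$k$-complex} is a finite simplicial complex of dimension at most $k$. Its faces are oriented, and $-\sigma$ is $\sigma$ with the opposite orientation. Manifolds are connected, and smooth manifolds carry their usual PL structure. We refer to \cite{RS} for PL topology. A \emph{drawing} is a PL map $g$ in general position into a $2k$-manifold. For disjoint $k$-faces $\sigma,\tau$, we write $g(\sigma)\cdot g(\tau)$ for the algebraic number of crossings.

A \emph{lattice} $(H,\varphi)$ is a free abelian group $H$ of finite rank with an integral bilinear form $\varphi$ of determinant $\pm1$ such that $\varphi(v,u)=\varepsilon\varphi(u,v)$. If $M$ is a closed $(k-1)$-connected $2k$-manifold, then $H_k(M;\Z)$ with the intersection form is a lattice.

The ring of rationals with odd denominator is $\Z_{(2)}$. For a ring $\Lambda$, $\HT(\Lambda)$ is the problem of deciding whether a finite system of polynomial equations with integer coefficients has a solution in $\Lambda$. By adding unknowns, one reduces in polynomial time to equations of the forms $\xi=1$, $\xi+\xi'=\xi''$ and $\xi\xi'=\xi''$. So we may assume that every equation reads
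\begin{equation}\label{quad}
\sum_{0\leq i\leq j\leq n}d_{ij}\xi_i\xi_j=0,\qquad\text{where }\xi_0=1\text{ and }|d_{ij}|\leq2 .
\end{equation}

We denote by $F$ the \emph{van Kampen--Flores complex}, that is, the $k$-skeleton of the simplex on $2k+3$ vertices. Its use as a building block goes back to \cite{FKT,MTW}. Fix disjoint $k$-faces $p,q$ of $F$, and let $w$ be the remaining vertex. The join $\partial p*\partial(w*q)$ is a $2k$-sphere which contains all faces of $F$ except $p$. Draw $p$ as the cone over $\partial p$ with apex at the barycentre of $q$. This gives the \emph{standard drawing} of $F$ in $S^{2k}$, and hence in $\mathbb R^{2k}$. It has a single crossing, which is between $p$ and $q$.

\section{Inversions and representations of a complex}

Let $K$ be a $k$-complex. For a $(k-1)$-face $\rho$, let $\delta\rho$ be the sum of the $k$-faces containing $\rho$, with their incidence signs. Let $A(K)=H^k(K;\Z)$ be the abelian group generated by the $k$-faces subject to the relations $\delta\rho=0$. Let $O(K)$ be the quotient of $A(K)\otimes A(K)$ by the relations
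\[
ab=\varepsilon\,ba\quad(a,b\in A(K)),\qquad\quad \sigma\tau=0\quad(\sigma,\tau\text{ $k$-faces with a common vertex}),
\]
where $ab$ stands for the class of $a\otimes b$. In particular $\sigma\sigma=0$. Equivalently, $O(K)$ has one generator for each unordered pair of disjoint $k$-faces, and one relation $(\delta\rho)\tau=0$, called a \emph{finger move}, for each $(k-1)$-face $\rho$ and each $k$-face $\tau$ disjoint from it.

Let $g$ be a drawing of $K$ in $\mathbb R^{2k}$, and let $\psi$ assign a vector of a lattice $(H,\varphi)$ to each $k$-face. Summing over the unordered pairs of disjoint $k$-faces, we set
\[
o(K):=\sum\bigl(g(\sigma)\cdot g(\tau)\bigr)\,\sigma\tau,\qquad\quad
\omega(\psi):=\sum\varphi\bigl(\psi(\sigma),\psi(\tau)\bigr)\,\sigma\tau .
\]
The element $o(K)\in O(K)$ is the classical \emph{van Kampen obstruction}. It does not depend on $g$. Composing $g$ with a reflection shows that $2o(K)=0$. We call $\psi$ a \emph{representation} of $K$ in $(H,\varphi)$ if $\omega(\psi)=o(K)$.

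Modulo $2$ this is a notion of the kind considered in \cite{BBBP}. The \emph{crossing graph} of $g$ joins two disjoint $k$-faces when they cross an odd number of times. To \emph{invert} a set $X$ of $k$-faces is to exchange edges and non-edges on the disjoint pairs inside $X$. A sequence $(X_i)_{i<m}$ gives each face an incidence vector $\psi(\sigma)\in\F^m$, and its total effect is $\omega(\psi)$, computed with the scalar product. Hence $\omega(\psi)=o(K)$ has a solution in $O(K)\otimes\F$ exactly when $m$ inversions and some finger moves erase the crossing graph. We call the least such $m$ the \emph{inversion index} of $K$. Over the integers, we rely on the following criterion.

\begin{theorem}[Pat\'ak and Tancer {\cite[Theorems 4 and 6]{PT}}]\label{PT}
Let $k\geq3$, let $M$ be a closed $(k-1)$-connected PL $2k$-manifold and let $K$ be a $k$-complex. If $K$ embeds topologically in $M$, then $K$ has a representation in the lattice $H_k(M;\Z)$. If $K$ has such a representation, then it has a PL embedding in $M$.
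\end{theorem}

We identify $\psi$ with $\sum_\sigma\sigma\otimes\psi(\sigma)$. Adding $\delta\rho\otimes v$ to $\psi$ changes $\omega(\psi)$ by
$\sum_\tau\varphi(v,\psi(\tau))(\delta\rho)\tau+\omega(\delta\rho\otimes v)$.
This is zero, since the faces containing $\rho$ meet pairwise. So $\omega(\psi)$ depends only on the class of $\psi$ in $A(K)\otimes H$. The same is true of the value $\psi(z)$ on a $k$-cycle $z$.

In $F$, if a $(k-1)$-face $\rho$ and a $k$-face $\tau$ are disjoint, then exactly two $k$-faces contain $\rho$ and miss $\tau$. Hence there is a homomorphism $\nu:O(F)\to\F$ which sends each product of disjoint faces to $1$. The standard drawing gives $o(F)=\pm pq$, so that
\begin{equation}\label{oF}
o(F)=pq,\qquad 2pq=0,\qquad \nu(o(F))=1 .
\end{equation}

\begin{lemma}\label{flores}
Let $\psi\in A(F)\otimes H$. If $\psi$ vanishes on all cycles, then $\psi=0$. If $\nu(\omega(\psi))=1$, then $\varphi(\psi(z),\psi(z'))$ is odd for some cycles $z,z'$.
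\end{lemma}

\begin{proof}
The relation $\delta\rho=0$ expresses the face $w*\rho$ in terms of faces that avoid $w$. So we may assume that $\psi$ is zero on the faces containing $w$. For every other face $\sigma$ we then have $\psi(\sigma)=\pm\psi(\partial(w*\sigma))$. Both assertions follow, the second because an odd sum has an odd term.
\end{proof}

\section{Gluing of faces, rank and representations}

The next lemma allows us to kill any product of two faces. In return, their sum becomes a face, and can be used in later steps.

\begin{lemma}\label{glue}
Let $\alpha,\beta$ be distinct $k$-faces of $K$, oriented arbitrarily. By a modification of size bounded in terms of $k$, one obtains a $k$-complex $K'$ and isomorphisms
\[
A(K')\cong A(K),\qquad O(K')\cong O(K)/\langle\alpha\beta\rangle
\]
which respect products, $\omega$ and $o$. The classes of the $k$-faces of $K$, and the class $\alpha+\beta$, are classes of $k$-faces of $K'$.
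\end{lemma}

\begin{proof}
Subdivide $\alpha$, without subdividing its boundary, so that it contains a $k$-face $\alpha_0$ with no vertex in $\partial\alpha$ or adjacent to $\partial\alpha$. Two nested Schlegel diagrams of the cross-polytope will do. Treat $\beta$ in the same way, orient the small faces like the large ones, and call the result $K_1$.

Send each $k$-face of $K_1$ to the face of $K$ containing it. The relations at the new $(k-1)$-faces say that the small faces of $\alpha$ are equal, and likewise for $\beta$. So we get an isomorphism $A(K_1)\cong A(K)$. Two faces of $K$ meet if and only if they contain faces of $K_1$ that meet, so also $O(K_1)\cong O(K)$. These isomorphisms respect $\omega$ and $o$, because $\varphi$ and crossing numbers are bilinear.

Now identify $\alpha_0$ with $\beta_0$ by a simplicial isomorphism that preserves orientation. By the choice of $\alpha_0$ and $\beta_0$, the quotient $K'$ is a simplicial complex and only their subfaces are identified. Let $\pi:K_1\to K'$ be the quotient map and let $\gamma:=\pi(\alpha_0)$.

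The presentations of $A(K_1)$ and $A(K')$ have the same relations, except at the facets of $\alpha_0$, $\beta_0$ and $\gamma$. There, a pair of relations $\alpha_0=\alpha'$, $\beta_0=\beta'$ is replaced by $\gamma=\alpha'+\beta'$, where $\alpha'$ and $\beta'$ are the neighbouring small faces. As $k\geq2$, the annulus $\alpha\setminus\alpha_0$ is connected. So the common relations already make all its faces equal, and likewise for $\beta$. The exceptional relations therefore only define $\alpha_0$, $\beta_0$ and $\gamma$. It follows that $\pi^*:A(K')\to A(K_1)$ is an isomorphism, and it sends $\gamma$ to $\alpha+\beta$.

The $k$-faces that meet $\gamma$ have classes $\alpha$, $\beta$ and $\alpha+\beta$, and $\alpha'$ meets $\beta'$ in $K'$. No other incidence changes. Since $\alpha\alpha=\beta\beta=0$ in both complexes, $\pi^*$ induces an isomorphism $O(K')\cong O(K_1)/\langle\alpha\beta\rangle$.

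Finally, let $\psi$ be an assignment of vectors on $K'$ and let $g$ be a drawing of $K'$. On $K_1$ use $\psi\circ\pi$ and a small perturbation of $g\circ\pi$. The pairs of faces with disjoint images under $\pi$ contribute exactly $\pi^*\omega(\psi)$ to $\omega(\psi\circ\pi)$ and $\pi^*o(K')$ to $o(K_1)$. Every other disjoint pair has one face in $\alpha$ and one in $\beta$, and contributes a multiple of $\alpha\beta$.
\end{proof}

Fix a lattice $(H,\varphi)$ of rank $m\geq1$. An \emph{odd system} is a sequence of pairs $(e_s,f_s)$ of vectors such that each $\varphi(e_s,f_s)$ is odd and vectors from different pairs are orthogonal. We allow $e_s=f_s$.

\begin{lemma}\label{frame}
Odd systems have a maximum length $r\leq m$. A vector orthogonal to all the vectors of an odd system of length $r$ is zero.
\end{lemma}

\begin{proof}
Take an odd system. If one of the vectors of a pair has odd square, replace the pair by two copies of that vector. The one or two distinct vectors of each pair now have odd Gram determinant, and so do all of them together. Hence the length is at most $m$, and their span $U$ over $\Z_{(2)}$ satisfies $H\otimes\Z_{(2)}=U\oplus U^\perp$. The determinant of $U^\perp$ is a unit. If $U^\perp\neq0$, it thus contains two vectors whose product is a unit. After clearing their odd denominators, they extend the system.
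\end{proof}

\begin{theorem}\label{univ}
Let $L_l(B)=\sum_{i,j}c^l_{ij}B_{ij}$, for $0\leq l\leq t$, be linear forms in the entries of a square matrix $B$, with integer coefficients written in unary. One can construct in polynomial time a $k$-complex $K$ which has a representation in $(H,\varphi)$ if and only if some integer matrix $B$ satisfies
\begin{equation}\label{rank}
\operatorname{rank}B\leq m,\qquad L_0(B)\text{ is odd},\qquad L_1(B)=\dots=L_t(B)=0 .
\end{equation}
\end{theorem}

\begin{proof}
Let $r$ be as in Lemma~\ref{frame}. Let $K_0$ be the disjoint union of the following complexes:
\begin{itemize}
\item copies $F_0,F_1,\dots,F_r$ of $F$, where the faces $p,q$ are named $p_0,q_0$ in $F_0$ and $a_s,b_s$ in $F_s$ for $s\geq1$;
\item boundaries of $(k+1)$-simplices, namely $X_i$ for each row $i$, $Y_j$ for each column $j$, and $P_l,Q_l$ for $1\leq l\leq t$.
\end{itemize}
We view these spheres as cycles, and choose in them positively oriented faces $x_i,y_j,p_l,q_l$. Drawing the components apart, we get $o(K_0)=p_0q_0+\sum_sa_sb_s$. By \eqref{oF}, each of these terms has order at most $2$.

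Let $R\subseteq O(K_0)$ be the subgroup generated by the following elements, where $0\leq l,l'\leq t$:
\begin{enumerate}
\item[(R1)] the products of an $x_i$ or a $y_j$ with one of $a_s,b_s,p_l,q_l$;
\item[(R2)] the products $x_ix_{i'}$, $y_jy_{j'}$, $p_lp_{l'}$, $q_lq_{l'}$, and the products $p_lq_{l'}$ with $l\neq l'$;
\item[(R3)] the elements $x_iy_j-\sum_{l=0}^tc^l_{ij}\,p_lq_l$.
\end{enumerate}
We apply Lemma~\ref{glue} repeatedly. First we kill (R1) and (R2); squares of faces are zero already. Next, for each $i,j$, we create faces of classes
\[
x_i+\sum_{l=0}^tc^l_{ij}\,p_l\qquad\text{and}\qquad y_j-\sum_{l=0}^tq_l
\]
by adding one term $\pm p_l$ or $-q_l$ at a time. The products killed in these steps lie in the span of (R1) and (R2). Then we glue these two faces. Modulo (R1) and (R2), their product is the element (R3). After polynomially many steps we reach a complex $K$ with $A(K)\cong A(K_0)$ and $O(K)\cong O(K_0)/R$. It has a representation if and only if some $\psi\in A(K_0)\otimes H$ satisfies
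\begin{equation}\label{cong}
\omega(\psi)-o(K_0)\in R .
\end{equation}

Suppose that $B$ satisfies \eqref{rank}. As a homomorphism, $B$ factors through $\Z^m$. Since $\varphi$ has determinant $\pm1$, there are $u_i,v_j\in H$ with $B_{ij}=\varphi(u_i,v_j)$. Take an odd system $(e_s,f_s)$ of length $r$. Give the faces $x_i,y_j,a_s,b_s$ the vectors $u_i,v_j,e_s,f_s$, and give all other faces the vector $0$. Modulo $R$,
\[
\omega(\psi)\equiv\sum_{i,j}B_{ij}\,x_iy_j+\sum_s\varphi(e_s,f_s)\,a_sb_s
\equiv\sum_{l=0}^tL_l(B)\,p_lq_l+\sum_sa_sb_s=o(K_0).
\]

Conversely, suppose that $\psi$ satisfies \eqref{cong}. We test \eqref{cong} against two kinds of homomorphisms on $O(K_0)$. The first, $\nu_s$, sets the faces outside $F_s$ to zero and then applies $\nu$. The second is defined for cycles $z,z'$ in different components of $K_0$ by
\[
\langle z,z'\rangle(\sigma\tau):=z_\sigma z'_\tau+\varepsilon z_\tau z'_\sigma\in\Z ,
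\]
where $z_\sigma$ is the coefficient of $\sigma$ in $z$. It respects the relations of $O(K_0)$. It sends $o(K_0)$ to $0$ and $\omega(\psi)$ to $\varphi(\psi(z),\psi(z'))$.

Let $s\geq1$. Since $\nu_s$ vanishes on $R$, we have $\nu_s(\omega(\psi))=1$. By Lemma~\ref{flores}, $\psi$ takes values $e_s,f_s$ with odd product on two cycles of $F_s$. If $z$ is a cycle of $F_s$ and $z'$ is a cycle of another component, not one of the $X_i$ or $Y_j$, then $\langle z,z'\rangle$ vanishes on $R$. Hence $\psi(z)$ and $\psi(z')$ are orthogonal. This shows that $(e_s,f_s)_{1\leq s\leq r}$ is an odd system. By Lemma~\ref{frame}, it also shows that $\psi$ vanishes on all cycles of $F_0$, $P_l$ and $Q_l$. In particular $\nu_0(\omega(\psi))=0$, by Lemma~\ref{flores}.

Set $B_{ij}:=\varphi(\psi(X_i),\psi(Y_j))$. This matrix has rank at most $m$. The homomorphisms
\[
\langle P_l,Q_l\rangle+\sum_{i,j}c^l_{ij}\langle X_i,Y_j\rangle\quad(l\geq1),\qquad\quad
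\nu_0+\sum_{i,j}c^0_{ij}\langle X_i,Y_j\rangle\pmod2
\]
vanish on (R1), (R2) and (R3). Applied to \eqref{cong}, they give $L_l(B)=0$ for $l\geq1$ and $L_0(B)\equiv1\pmod2$.
\end{proof}

\section{Highly connected manifolds and rational points}

We need the following known fact, whose idea goes back to J.~Robinson \cite{Ro}.

\begin{lemma}\label{local}
The problems $\HT(\Q)$ and $\HT(\Z_{(2)})$ reduce to each other in polynomial time.
\end{lemma}

\begin{proof}
Given a system \eqref{quad} over $\Q$, replace the condition $\xi_0=1$ by $\xi_0^2=1+\eta_1^2+\dots+\eta_4^2$. A solution of the new system in $\Z_{(2)}$ has $\xi_0\neq0$, so it gives a rational solution of the old one. A rational solution of the old system gives an integer solution of the new one, by clearing denominators and using the four-square theorem.

For the other reduction it is enough to check that a rational $\xi$ lies in $\Z_{(2)}$ if and only if $7\xi^2+2$ is a sum of three rational squares. By the three-square theorem, a positive rational fails to be such a sum exactly when it equals $4^au$ with $a\in\Z$, $u\in\Z_{(2)}$ and $u\equiv7\pmod8$. If $\xi\in\Z_{(2)}$, then $7\xi^2+2$ is $2$ modulo $4$ or $1$ modulo $8$. Otherwise $\xi=2^{-a}v$ with $a\geq1$ and $v$ a unit, and $7\xi^2+2=4^{-a}(7v^2+2\cdot4^a)$ has the excluded form.
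\end{proof}

Let $(H,\varphi)$ be a lattice of rank $m\geq1$ and let $K$ be a $k$-complex. Compute the crossing numbers of a linear drawing of $K$ with vertices on the moment curve. The equation $\omega(\psi)=o(K)$ becomes a quadratic system of polynomial size, whose unknowns are the coordinates of $\psi$ and the multiplicities of the finger moves. Suppose that it has a solution in $\Z_{(2)}$, with odd common denominator $d$. Multiplying the equations by $d^2$ gives $\omega(d\psi)=d^2o(K)=o(K)$ in $O(K)$. So $K$ has a representation if and only if this system is solvable in $\Z_{(2)}$.

In the other direction we use the usual passage from quadratic equations to a rank condition (compare \cite{BFS}). Take a system \eqref{quad}. Impose on a matrix $B$ of order $n+m$ the following homogeneous linear conditions:
\begin{itemize}
\item $B$ is symmetric and block diagonal, with blocks $B'=(B_{ij})_{0\leq i,j\leq n}$ and $B_{00}I_{m-1}$;
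\item $\sum d_{ij}B_{ij}=0$ for each equation of the system.
\end{itemize}
Set $L_0(B):=B_{00}$. If \eqref{rank} holds, then $B'$ has rank one. Hence $B_{ij}=B_{00}\xi_i\xi_j$ for $i,j\leq n$, where $\xi_i:=B_{0i}/B_{00}\in\Z_{(2)}$, and the $\xi_i$ solve the system. Conversely, a solution with odd common denominator $d$ gives $B':=(d^2\xi_i\xi_j)$. With Theorem~\ref{univ} and Lemma~\ref{local}, we obtain:

\begin{theorem}\label{equiv}
Fix $k\geq2$ and a nonzero lattice. Deciding whether a $k$-complex has a representation in this lattice is polynomially equivalent to $\HT(\Q)$.
\end{theorem}

Theorem~\ref{A} follows by Theorem~\ref{PT}. Since $\HT(\Q)$ contains the problem of solving linear equations in $\{0,1\}$, all the embedding problems of Theorem~\ref{A} are NP-hard.

Lemma~\ref{flores}, the proofs of Section~3 and the last reduction remain valid over $\F$. One replaces $O(K)$ by $O(K)\otimes\F$, both $\Z$ and $\Z_{(2)}$ by $\F$, and the lattice by $\F^m$ with the scalar product, and reads ``odd'' as ``equal to $1$''. Since $\HT(\F)$ is NP-complete and a representation over $\F$ is a short certificate, we get a contrast with tournaments, where bounded index is characterized by finitely many obstructions \cite{BBBP}:

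\begin{proposition}
For fixed $k\geq2$ and $m\geq1$, deciding whether a $k$-complex has inversion index at most $m$ is NP-complete.
\end{proposition}

\section{Manifolds with an undecidable embedding problem}

We now arrange that one of the representing vectors must be carried by a manifold other than a sphere. Let $T$ be a closed smooth $k$-manifold, and let $T^\circ$ be $T$ minus an open disc. Let $F_T$ be obtained from $F$ by replacing the face $p$ with $T^\circ$, glued along $\partial p$. We keep the name $p$ for this piece and still call the pieces \emph{faces}. The \emph{basic cycles} of $F_T$ are the $\partial(w*\sigma)$, where $\sigma$ is a $k$-face avoiding $w$. The one with $\sigma=p$ is a copy $T'$ of $T$ which contains $T^\circ$. The others are $k$-spheres.

\begin{lemma}\label{yes}
Suppose that $T$ and a standard $k$-sphere $\Sigma$ are smooth submanifolds of a $2k$-manifold $M$, and that they meet transversally in exactly one point. Then $M$ contains a PL copy of $F_T$ which coincides with $T\cup\Sigma$ outside a small ball around that point.
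\end{lemma}

\begin{proof}
Remove that ball from $M$. Remove from $S^{2k}$ a small ball around the crossing of the standard drawing. In both boundary spheres we see the link formed by two complementary coordinate spheres. Glue the boundaries, matching $p$ with $T$ and $q$ with $\Sigma$. The resulting manifold is $M\#S^{2k}=M$. The face $p$ has become $T^\circ$, the face $q$ is again a disc, and no crossing remains.
\end{proof}

For $T=S^k$ the next lemma is in \cite{PT}; see also \cite{DS}.

\begin{lemma}\label{no}
Under any topological embedding $f$ of $F_T$ in a closed PL $2k$-manifold $M$, the images of some two basic cycles have intersection number $1$ modulo $2$.
\end{lemma}

\begin{proof}
We work modulo $2$. For a drawing $h$ of $F_T$ in $M$, let $v(h):=\sum h(\sigma)\cdot h(\tau)$, summed over the unordered pairs of disjoint $k$-faces. In a generic homotopy these terms change only when a $(k-1)$-face passes through a $k$-face disjoint from it, and then exactly two of them change. So $v$ is a homotopy invariant. It is $0$ for drawings close to $f$.

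Let $g$ be the standard drawing of $F$ in a ball of $M$. The closed star of $w$ is contractible and contains all the $(k-1)$-faces. Hence $f$ is homotopic to a drawing $h$ which equals $g$ on this star and is otherwise in general position with respect to $g$. Put $z_\sigma:=h(\sigma)+g(\sigma)$. This cycle is zero if $w\in\sigma$, and is homologous to $f(\partial(w*\sigma))$ otherwise. Expanding, we get
\[
0=v(h)=v(g)+\sum_\tau\Bigl(\sum_{\sigma\cap\tau=\emptyset}g(\sigma)\Bigr)\cdot z_\tau+\sum_{\{\sigma,\tau\}}z_\sigma\cdot z_\tau .
\]
Each inner sum is a cycle in a ball, so the middle term vanishes. As $v(g)=1$, some $z_\sigma\cdot z_\tau$ equals $1$.
\end{proof}

We will also use a standard fact. If $M$ is the boundary of a compact manifold $W$, then the intersection form vanishes on the kernel of $H_k(M;\F)\to H_k(W;\F)$.

\begin{proof}[Proof of Theorem~\ref{B}]
\emph{The group.} Let $I,J\subseteq\mathbb N$ be disjoint recursively enumerable sets such that no recursive set contains $I$ and misses $J$. The idea of building such a pair into a group presentation is Miller's \cite{Mi}. Put $u_n:=[b,a^{-n}ca^n]$ and
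\[
G_0:=\langle a,b,c,h\mid u_n=1\ (n\in I),\ u_n=h\ (n\in J)\rangle .
\]
The element $h$ has infinite order. To see this, map $G_0$ to the unrestricted wreath product of the free group $\langle x,y\rangle$ with $\Z$. Send $a$ to the shift. Send $b$ and $h$ to the functions supported at $0$ with values $x$ and $[x,y]$, and send $c$ to the function equal to $y$ on $J$ and to $1$ elsewhere. All relations hold.

By Higman's theorem \cite{Hi}, a finitely generated group with a recursively enumerable set of relations embeds in a finitely presented group. So $G_0\subseteq G_1$ with $G_1$ finitely presented. Let $G:=\langle G_1,g\mid g^2=h\rangle$, an amalgamated product of $G_1$ and $\Z$. Define $\chi:G\to\F$ by $\chi(G_1)=0$ and $\chi(g)=1$. An element of finite order in an amalgamated product is conjugate into a factor. Hence \emph{$\chi$ vanishes on the elements of finite order}.

\emph{The manifold.} Attach $1$-handles and $2$-handles to a $2k$-ball to get a compact orientable smooth manifold $N_0$ with fundamental group $G$. Every element of $G$ is represented by a loop in $\partial N_0$. If $k=2$, we also take an interior connected sum with $S^2\times S^2$. Let $\beta:=\dim H_k(N_0;\F)$ and $T:=S^1\times S^{k-1}$.

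Choose $2\beta+1$ disjoint circles in $\partial N_0$ representing $g$. To each of them attach a copy of $T\times D^k$, by identifying a tubular neighbourhood of the circle in $\partial N_0$ with one of $S^1\times\{*\}\times\{*\}$ in $T\times\partial D^k$. Call the result $N$. Let $M=\partial(N\times[0,1])$ be its double. We regard $N$ as one half of $M$, and write $N_0'$ for the copy of $N_0$ in the other half.

Let $T_j\subseteq N$ be the core $T\times\{0\}$ of the $j$th copy, and let $c_j\subseteq T_j$ be the circle $S^1\times\{*\}$. The double of a fibre $D^k$ that misses $c_j$ and the attaching region is a sphere $\Sigma_j$. It meets $T_j$ transversally in one point. By Lemma~\ref{yes}, $M$ contains $2\beta+1$ pairwise disjoint copies $F^j$ of $F_T$, all disjoint from $N_0'$, with $c_j\subseteq F^j$.

\emph{The complexes.} Fix a triangulation of $M$ in which $N$, $N_0$, the $F^j$ and the $c_j$ are subcomplexes. Given $n$, compute a subdivision with a simple closed edge path $C_n\subseteq\partial N_0\cap\partial N$ that represents $u_n$ up to conjugacy. This is done by spelling out the word and putting the loop in general position in $\partial N_0$, which has dimension at least $3$. Let $K_n$ be the union of the $2$-skeleton of $N$, the complexes $F^j$, and an abstract cone over $C_n$. It is a $k$-complex.

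\emph{If $n\in I$, then $K_n$ has a PL embedding in $M$.} It is enough to find a properly embedded disc in $N_0'$ bounded by $C_n$. Since $u_n=1$, there is a singular one. For $k\geq3$, general position makes it embedded. For $k=2$ we use Norman's trick \cite{No}. Take a generically immersed disc that misses the summand $S^2\times S^2$, and tube it to $S^2\times\{*\}$. It now meets the sphere $\{*\}\times S^2$, whose normal bundle is trivial, in exactly one point. Each double point is removed by tubing one sheet, along an arc in the other sheet, into a parallel copy of that sphere.

\emph{If $n\in J$, then $K_n$ has no topological embedding in $M$.} Suppose that $f$ is one, and let $f':K_n\to N$ be its composite with the folding map $M\to N$. Up to homotopy, $N$ is $N_0$ with the $T_j$ attached by identifying each $c_j$ with the loop $g$. Projecting the $T_j$ to their first factors gives a retraction $N\to N_0$, by which we regard $\chi$ as a class in $H^1(N;\F)$. Projecting $T_i$ to its second factor, and the rest to a point, gives an integral class of degree $k-1$. Let $\theta_i$ be its reduction modulo $2$. Then $\chi\smile\theta_i$ takes the value $1$ on $T_i$ and $0$ on the other $T_j$. Since $H_k(N;\F)=H_k(N_0;\F)\oplus\bigoplus_j\F[T_j]$, the common kernel $D$ of these classes has dimension $\beta$.

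We claim that $f'$ sends every basic cycle of every $F^j$ into $D$. For the spheres this holds because products of classes of positive degree vanish on a sphere. Consider the remaining cycle $T'\cong S^1\times S^{k-1}$. As $u_n=g^2$, the square of $c_j$ is null-homotopic in $K_n$. So the image of $c_j$ in $G$ has finite order, and $f'^*\chi$ vanishes on $c_j$. If $k\geq3$, then $f'^*\chi$ is therefore zero on $T'$. If $k=2$, then $f'^*\theta_i$ also vanishes on $c_j$, because it is the reduction of an integral class. On a torus, two classes of degree one that vanish on the same factor have product zero. This proves the claim.

Let $E\subseteq H_k(M;\F)$ be spanned by the images under $f$ of all the basic cycles. By the claim, the kernel of $E\to H_k(N;\F)$ has codimension at most $\beta$. The intersection form vanishes on this kernel, so its rank on $E$ is at most $2\beta$. On the other hand, the sets $f(F^j)$ are pairwise disjoint. By Lemma~\ref{no} there are $e_j,e'_j\in E$, for $1\leq j\leq2\beta+1$, such that $(e_i\cdot e'_j)$ is the identity matrix. This is a contradiction.

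Thus the set of $n$ for which $K_n$ embeds in $M$ contains $I$ and misses $J$, so it is not recursive.
\end{proof}

To dispense with the fundamental group, we use an example of Arkowitz and Lupton \cite[Example 5.1]{AL}; for its realization as a manifold see also \cite{CL}. \emph{There is a closed simply connected smooth manifold $V$ of dimension $208$, with $H^2(V;\Q)=0$ and $H^8(V;\Q)\neq0$, such that every self-map of its rationalization $V_\Q$ has degree $0$, $1$ or $-1$.}

Let $k\geq417$, and put
\[
Z:=V\#(S^2\times S^{206}),\qquad T:=Z\times S^{k-208},\qquad M:=T\times S^k .
\]
These manifolds are simply connected. Projecting, and collapsing the summand $V$, gives a retraction $\rho$ of $T$ onto a sphere $S_0=S^2\times\{*\}$. The group $H^2(T;\Z)$ is infinite cyclic, generated by the pullback $x$ of a generator of $H^2(S_0;\Z)$.

\begin{lemma}\label{rigid}
If $h:T\to T$ has odd degree, then $h^*x=\pm x$.
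\end{lemma}

\begin{proof}
As $k-208>208$, the group $H^{208}(T;\Z)$ is generated by the orientation class $\zeta$ of $Z$. Write $h^*\zeta=a\zeta$ and $h^*x=\xi x$. Since $x$ divides $\zeta$ in the cohomology ring, $\xi$ divides $a$. Likewise $a$ divides the degree of $h$, so $a\neq0$. It remains to show that $|a|\leq1$.

The composite $Z\to T\xrightarrow{h}T\to Z\to V\to V_\Q$ has degree $a$. The separating sphere of the connected sum is homotopic to the Whitehead product of $S^2$ and $S^{206}$. Its image is null-homotopic because $\pi_2(V_\Q)=0$. So the composite factors, up to homotopy, through $V\vee(S^2\times S^{206})$. On $V$ it has degree $0$ or $\pm1$, since it extends to $V_\Q$. On $S^2\times S^{206}$ it has degree $0$, since by Poincar\'e duality a map of nonzero degree would be injective on $H^8(V;\Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
We reduce from $\HT(\Z)$, which is undecidable \cite{Ma}. Equations are encoded by Whitehead products, as in \cite{CKMVW}. Apply Lemma~\ref{yes} to $T\times\{*\}$ and a fibre $S^k$ that misses $S_0$. This gives a copy of $F_T$ in $M$ with $S_0\subseteq T^\circ$.

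Take a system \eqref{quad}. Attach $2$-spheres $S_1,\dots,S_n$ to $F_T$ at a point of $S_0$. For each equation, attach a $4$-cell along $\sum d_{ij}[S_i,S_j]$. Using simplicial mapping cylinders as in \cite{CKMVW}, we compute a complex $K$ which is homotopy equivalent to this space relative to $F_T$, and whose simplices outside $F_T$ have dimension at most $4$.

A map from $S_0\vee\dots\vee S_n$ to $S^2$ with degree $\xi_i$ on $S_i$ sends this attaching class to $(\sum d_{ij}\xi_i\xi_j)[\iota,\iota]$, where $\iota$ generates $\pi_2(S^2)$. The element $[\iota,\iota]\in\pi_3(S^2)$ has infinite order. So the map extends over the $4$-cells if and only if all the sums $\sum d_{ij}\xi_i\xi_j$ vanish.

If the system has an integer solution, it follows that the inclusion of $F_T$ extends to a map $K\to M$. Since $k+4<2k$, general position relative to $F_T$ makes this map a PL embedding.

Conversely, let $f:K\to M$ be a topological embedding, and let $f':K\to T$ be its composite with the projection. As $M$ bounds $T\times D^{k+1}$, Lemma~\ref{no} shows that $f'$ has odd degree on some basic cycle. This cycle is not a sphere, because the top class of $T$ is a product of classes of positive degree. So it is $T'$. By Lemma~\ref{rigid}, $\rho\circ f'$ has degree $\xi_0=\pm1$ on $S_0$. Let $\xi_i$ be its degree on $S_i$. Since $\rho\circ f'$ is defined on all of $K$, the integers $\xi_i/\xi_0$ solve the system.
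\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AL} M. Arkowitz, G. Lupton, Rational obstruction theory and rational homotopy sets, Math. Z. 235 (2000) 525--539.
\bibitem{BBBP} H. Belkhechine, M. Bouaziz, I. Boudabbous, M. Pouzet, Inversion dans les tournois, C. R. Math. Acad. Sci. Paris 348 (2010) 703--707.
\bibitem{BFS} J. F. Buss, G. S. Frandsen, J. O. Shallit, The computational complexity of some problems of linear algebra, J. Comput. System Sci. 58 (1999) 572--596.
\bibitem{CKMVW} M. \v Cadek, M. Kr\v c\'al, J. Matou\v sek, L. Vok\v r\'inek, U. Wagner, Extendability of continuous maps is undecidable, Discrete Comput. Geom. 51 (2014) 24--66.
\bibitem{CL} D. Crowley, C. L\"oh, Functorial seminorms on singular homology and (in)flexible manifolds, Algebr. Geom. Topol. 15 (2015) 1453--1499.
\bibitem{DS} S. Dzhenzher, A. Skopenkov, A quadratic estimation for the K\"uhnel conjecture on embeddings, arXiv:2208.04188.
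\bibitem{FKT} M. H. Freedman, V. S. Krushkal, P. Teichner, Van Kampen's embedding obstruction is incomplete for 2-complexes in $\mathbb R^4$, Math. Res. Lett. 1 (1994) 167--176.
\bibitem{FK} R. Fulek, J. Kyn\v cl, $\Z_2$-genus of graphs and minimum rank of partial symmetric matrices, arXiv:1903.08637.
\bibitem{Hi} G. Higman, Subgroups of finitely presented groups, Proc. Roy. Soc. London Ser. A 262 (1961) 455--475.
\bibitem{Ma} Yu. V. Matiyasevich, Enumerable sets are Diophantine, Dokl. Akad. Nauk SSSR 191 (1970) 279--282.
\bibitem{MTW} J. Matou\v sek, M. Tancer, U. Wagner, Hardness of embedding simplicial complexes in $\mathbb R^d$, J. Eur. Math. Soc. 13 (2011) 259--295.
\bibitem{Mi} C. F. Miller III, The word problem in quotients of a group, in: Aspects of Effective Algebra, 1981, 246--250.
\bibitem{Mo} B. Mohar, A linear time algorithm for embedding graphs in an arbitrary surface, SIAM J. Discrete Math. 12 (1999) 6--26.
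\bibitem{No} R. A. Norman, Dehn's lemma for certain 4-manifolds, Invent. Math. 7 (1969) 143--147.
\bibitem{PT} P. Pat\'ak, M. Tancer, Embeddings of $k$-complexes into $2k$-manifolds, Discrete Comput. Geom. 71 (2024); numbering as in arXiv:1904.02404.
\bibitem{Ro} J. Robinson, Definability and decision problems in arithmetic, J. Symbolic Logic 14 (1949) 98--114.
\bibitem{RS} C. P. Rourke, B. J. Sanderson, Introduction to Piecewise-Linear Topology, Springer, 1972.
\end{thebibliography}

\end{document}
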